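\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}[lemma]{Remark}

\newcommand{\proofend}{$\Box$\bigskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}
\def\proof{\paragraph{Proof.}}

\begin{document}

\title{Mather's $\beta$-function and the uniqueness\\ of almost all Markov numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Zagier proved that the number of Markov triples with entries at most $X$ is asymptotic to $C_0(\log X)^2$. The same formula for the number of distinct Markov numbers would follow from the uniqueness conjecture of Frobenius. We prove this formula unconditionally, by showing that uniqueness fails for at most $O((\log X)^{1+\eps})$ of these triples. More generally, on every hyperbolic torus with one cusp or one hole, only $O(L^{1+\eps})$ pairs of simple closed geodesics of length at most $L$ have equal lengths without being related by an isometry. The proof rests on the convexity of Mather's $\beta$-function and on the exact size of the defect in the resulting Dowker-type inequalities.
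\end{abstract}

\section{Introduction} \label{sect:intro}

A Markov triple is a solution in positive integers $a\le b\le m$ of the equation
$$
a^2+b^2+m^2=3abm,
$$
and the entries of these triples, $1,2,5,13,29,34,\ldots$, are the Markov numbers. Every Markov number is the largest entry of some triple. The uniqueness conjecture, which goes back to Frobenius \cite{Fr}, says that there is only one such triple. It has been proved under arithmetic restrictions, for instance when $m$ is a prime power \cite{Ba,Bu,Sc1}. See \cite{Ai} for a survey.

Zagier \cite{Za} showed that the number of triples with $m\le X$ is
\begin{equation} \label{eqn:Zag}
C_0(\log X)^2+O\big(\log X\,(\log\log X)^2\big),\qquad C_0=0.1807\ldots,
\end{equation}
and McShane and Rivin \cite{MR1,MR2} gave a geometric proof with a slightly better error term. This formula counts Markov numbers with multiplicity. To the best of our knowledge, the asymptotics of the set of Markov numbers has remained open, and so has the question whether uniqueness holds for a positive proportion of them. In this article we settle both problems.

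\begin{theorem} \label{thm:Markov}
For every $\eps>0$, the number of Markov triples with $m\le X$ that share their largest entry with another triple is $O((\log X)^{1+\eps})$. Consequently, the uniqueness conjecture holds for almost all Markov numbers, and the number of distinct Markov numbers not exceeding $X$ is
$$
C_0(\log X)^2+O\big((\log X)^{1+\eps}\big).
$$
\end{theorem}

We do not prove the uniqueness conjecture itself.

By the work of Cohn \cite{Co}, Markov numbers encode the lengths of simple closed geodesics on the modular torus. Schmutz Schaller \cite{Sc2} conjectured that on any once-punctured hyperbolic torus at most six simple closed geodesics have the same length. McShane and Parlier \cite{MP} showed that this can fail for tori with a hole, and that on a generic surface, in the sense of Baire, all simple lengths are distinct. The next result has no genericity assumption. Here and below, the boundary is not counted as a geodesic.

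\begin{theorem} \label{thm:tori}
Let $\Sigma$ be a hyperbolic torus with one cusp or one geodesic boundary component. For every $\eps>0$, the number of pairs of simple closed geodesics of equal length at most $L$ that are not related by an isometry of $\Sigma$ is $O_{\Sigma,\eps}(L^{1+\eps})$.
\end{theorem}

The total number of simple closed geodesics of length at most $L$ has order $L^2$. Thus almost every simple length has only the multiplicity forced by symmetry, and this multiplicity is at most six.

Our starting point is the observation of Albers and Tabachnikov \cite{AT} that Dowker's inequalities \cite{Do} for extremal polygons express the convexity of Mather's $\beta$-function. Simple geodesics on a torus are also action minimizers. The corresponding convex function is, up to squaring, the norm of McShane and Rivin; see Sorrentino and Veselov \cite{SV}. Its convexity was used by McShane \cite{Mc} and Gaster \cite{Ga} to order Markov numbers. We use the defect in the Dowker-type inequality. It is exponentially small, and it is dominated by the shortest geodesic whose slope lies between the given slopes.

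The smallness of the defect forces pairs of equal length to satisfy linear relations. This step is the determinant method of Jarn\'\i k \cite{Ja} and Bombieri and Pila \cite{BP}. After a suitable subdivision, the pairs lie on graphs of rational linear maps. The main point is then to compare the leading terms of the defects, and to show that a linear map carrying many such pairs is a symmetry.

\section{Simple geodesics and minimal action} \label{sect:action}

We begin with standard facts, for which we refer to \cite{MR1,MR2,MP}. Identify $H_1(\Sigma,\Z)$ with $\Z^2$. Oriented simple closed geodesics correspond bijectively to primitive vectors $v$. Let $\|v\|$ be half the length of the geodesic, and put $t(v)=2\cosh\|v\|$. Two vectors that form a basis of $\Z^2$ are called \emph{neighbors}. Neighbors satisfy the trace identities
\begin{equation} \label{eqn:trace}
\begin{gathered}
t(u+v)+t(u-v)=t(u)t(v),\\
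t(u)^2+t(v)^2+t(u+v)^2-t(u)t(v)t(u+v)=-\mu,
\end{gathered}
\end{equation}
where $\mu\ge0$ depends only on $\Sigma$ and vanishes in the case of a cusp.

The function $\|\cdot\|$ extends by homogeneity and continuity to a norm on $\R^2$. Indeed, smoothing the crossings of two oriented simple multicurves gives a simple multicurve of the same total length in the sum of their classes. Up to normalization, $\|\cdot\|^2$ is Mather's $\beta$-function of the geodesic flow.

Let $\Gamma\subset GL(2,\Z)$ be the group of matrices that preserve this norm. It contains $-1$ and is finite, so its order is at most $12$. Since simple lengths determine a marked hyperbolic torus, its elements are induced by isometries. For the modular torus $\Gamma$ has order $12$, and the $\Gamma$-orbits of primitive vectors $v$ correspond bijectively to Markov triples, with $t(v)=3m$; see \cite{Co,Ai}.

The \emph{height} of $v=(v_1,v_2)$ is $|v|=|v_1|+|v_2|$. The notations $\ll$ and $O(\cdot)$ allow constants that depend on $\Sigma$. A \emph{support functional} at $x\ne0$ is a linear function $\lambda\le\|\cdot\|$ with $\lambda(x)=\|x\|$. All cones are open and convex, with vertex at the origin.

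McShane and Rivin found that the unit ball has a corner in every rational direction and is very flat elsewhere. The following formula makes this precise. In the case of a cusp it is closely related to a product formula of Hines \cite{Hi}, and the corners are also computed in \cite{Ga}. We include a proof.

\begin{lemma} \label{lm:series}
One has
$$
\|z\|=\sum_w c(w)\,|\det(w,z)|,\qquad c(w)=\frac12\log\frac{t(w)^2+\mu}{t(w)^2-4},
$$
where the sum is over primitive vectors up to sign.
\end{lemma}

\proof
Let $u,v$ be neighbors. The first identity in \eqref{eqn:trace} gives
$$
t(v+ju)=Ae^{j\|u\|}+Be^{-j\|u\|},\qquad j\in\Z,
$$
and the second gives $AB=e^{2c(u)}$. Letting $j\to\pm\infty$, we see that $\log A$ and $\log B$ are the derivatives of the norm at $u$ in the directions $v$ and $-v$. Hence the gradient of the norm jumps by $2c(u)\det(u,\cdot)$ when one crosses the ray of $u$ counterclockwise.

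It remains to show that these jumps account for the whole variation of the gradient. Cut the plane along all primitive vectors of height at most $n$. This gives $O(n^2)$ cones, each spanned by neighbors $u,v$ with $n<|u|+|v|\le 2n$. For large $n$ the cones are narrow, so $\log A\ge\|v\|/2$. This exceeds $c(u)$, because either $\|v\|$ is large or $c(u)$ is small. Thus $A>B$. Since $A+B=t(v)$, we have
$$
\big(e^{\|v\|}-A\big)\big(A-e^{-\|v\|}\big)=AB-1\ll e^{-2\|u\|},
$$
and therefore $0\le\|v\|-\log A\ll e^{-2\|u\|-2\|v\|}$. The same holds with $u$ and $v$ interchanged. So the one-sided gradients at $u$ and $v$, taken from inside the cone, differ by an amount exponentially small in $n$.

By convexity, the total variation of the gradient inside all these cones tends to zero. The difference between the norm and the series is therefore linear. It is also even, so it vanishes.
\proofend

In particular, the norm is strictly convex. The weight $c(w)$ is a decreasing function of $\ell=\|w\|$, and
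\begin{equation} \label{eqn:c}
c=\tfrac{\mu+4}{2}\,e^{-2\ell}\big(1+O(e^{-2\ell})\big),\qquad \Big|\frac{dc}{d\ell}\Big|\ll e^{-2\ell}.
\end{equation}
Counting lattice points gives, for $n\ge1$ and $k=1,2$,
\begin{equation} \label{eqn:tail}
\sum_{\|w\|\ge n}|w|^k e^{-2\|w\|}\ll n^{k+1}e^{-2n}.
\end{equation}
Across a cone $A$, the gradient of the norm changes by
\begin{equation} \label{eqn:sigma}
2\det(\sigma(A),\cdot),\qquad\text{where}\quad \sigma(A)=\sum_{w\in A}c(w)\,w
\end{equation}
and the sum is over primitive vectors.

The next lemma is the Dowker-type inequality, together with its defect.

\begin{lemma} \label{lm:Dowker}
Let $z_1,z_3$ span a cone $B$, and let $z_2=az_1+bz_3$ with $a,b>0$. Then
$$
a\|z_1\|+b\|z_3\|-\|z_2\|=2\sum_{w\in B}c(w)\min\big(a|\det(w,z_1)|,\ b|\det(w,z_3)|\big)>0.
$$
\end{lemma}

\proof
Apply Lemma \ref{lm:series}. The numbers $\det(w,z_1)$ and $\det(w,z_3)$ have opposite signs exactly when $\pm w\in B$.
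\proofend

We fix some conventions for the rest of the article. Let $R$ be large, and put
$$
T=K\log R,
$$
where $K$ is a sufficiently large absolute constant. We write $a\lesssim b$, or $a=O^*(b)$, if $|a|\le R^Cb$ for all large $R$, with an absolute constant $C$ that \emph{does not depend on} $K$. Thus a quantity $O^*(e^{-T})$ is smaller than any of the fixed negative powers of $R$ that occur below. We often use the following consequence of Cramer's rule: a linear functional that is $O^*(b)$ on a basis consisting of integer vectors of size $O^*(1)$ is itself $O^*(b)$.

Changing signs, we take all primitive vectors in the half-plane $0\le\arg<\pi$. A primitive vector is \emph{short} if its norm is at most $T$. The short vectors cut the half-plane into $O(T^2)$ cones, which we call \emph{sectors}. By \eqref{eqn:tail} and \eqref{eqn:sigma}, the support functionals in one sector differ by $O^*(e^{-2T})$.

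\section{Farey cones} \label{sect:cones}

In this section we cover almost all primitive vectors of norm at most $R$ by cones in which the weights $c(w)$ are widely separated.

\subsection{The Farey tree} \label{subsect:tree}

Start with the two quadrants of the upper half-plane. A cone spanned by neighbors $u,v$ has the \emph{mediant} $u+v$, which splits it into two such cones, its children. The cones obtained in this way are the \emph{Farey cones}. They form two binary trees.

Every primitive vector $w$ off the axes is the mediant of exactly one Farey cone, called the cone of $w$. The other primitive vectors in that cone are the \emph{descendants} of $w$. They lie on the two sides of $w$. A \emph{chain} is a set of vectors of which, among any two, one is a descendant of the other.

A cone $A$ inside a quadrant contains a unique primitive vector of least height, its \emph{leading vector} $w(A)$. Moreover, $A$ is contained in the cone of $w(A)$.

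We only consider Farey cones that contain a primitive vector of norm at most $R$. Their generators have height $O(R)$. For such a cone $J$, spanned by $u,v$, put
$$
\nu(J)=\min(\|u\|,\|v\|),\qquad \wt(J)=R/\nu(J).
$$
We call $\wt(J)$ the weight of $J$; note that $\wt(J)\gg1$. Along a descending path of cones that starts at $J$, the $k$-th mediant has height $\gg k\nu(J)$. Hence a chain in $J$ has $O(\wt(J))$ elements of norm at most $R$.

\begin{lemma} \label{lm:avoid}
Let $E$ be a nonempty finite set of rays in the closure of a Farey cone $J$. Consider the maximal Farey cones in $J$ whose closures avoid $E$. They are disjoint, and their total weight is $O(|E|\wt(J)\log R)$. They contain all but $O(|E|\wt(J))$ of the primitive vectors in $J$ of norm at most $R$.
\end{lemma}

\proof
The cones whose closures contain a given ray form at most two descending paths, each of length $O(\wt(J))$. A vector that is not covered is the mediant of a cone on one of these paths. This gives the last claim.

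Each maximal cone is the sibling of a cone on one of the paths. The siblings along a path are disjoint, so a vector is a generator of at most two of them. Their generators are generators of $J$ or mediants along the path. Hence their total weight is $\ll\sum_{k\ll R}R/(k\nu(J))\ll\wt(J)\log R$.
\proofend

\subsection{Good cones} \label{subsect:good}

Suppose that the closure of a Farey cone $J$, spanned by $u,v$, contains no short vector. Let $\lambda$ be a support functional at a point of $J$. Since $J$ lies in a sector, $\lambda(u)$ and $\lambda(v)$ differ from $\|u\|$ and $\|v\|$ by $O^*(e^{-2T})$. So every integer vector in $J$ has norm at least $\|u\|+\|v\|-1$. By \eqref{eqn:tail}, the support functionals in $J$ differ by $O^*(e^{-2\nu(J)})$, and
\begin{equation} \label{eqn:linear}
\|z\|=\lambda(z)+O^*(e^{-2\nu(J)})\qquad\text{for } z\in\overline J,\ |z|\ll R.
\end{equation}
Also, $\lambda(z)\ge\nu(J)-\frac12$ for every nonzero integer vector $z\in\overline J$.

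We call such a cone \emph{good} if, in addition, every support functional $\lambda$ in $J$ satisfies
\begin{equation} \label{eqn:Dioph}
|\lambda(z)|\ge e^{T-2\nu(J)}\qquad\text{for all } z\in\Z^2,\ 0<|z|\le R^4.
\end{equation}

\begin{lemma} \label{lm:cover}
There is a family of disjoint good cones of total weight $O(R\log^4R)$ that contains all but $O(R\log^3R)$ of the primitive vectors of norm at most $R$.
\end{lemma}

\proof
Let $E$ consist of the rays of the short vectors, and of the rays at which some support functional vanishes on an integer vector $z$ with $0<|z|\le R^4$. By strict convexity, each direction of $z$ gives one ray, up to sign. Two independent vectors $z$ cannot give rays in the same sector, for then a support functional would be $O^*(e^{-2T})$. Thus $|E|=O(T^2)$.

Apply Lemma \ref{lm:avoid} to $E$ in the two quadrants. Then apply it again in each resulting cone $J_0$, this time to the two boundary rays of $J_0$. We obtain cones $J$ with the required total weight and the required number of uncovered vectors. It remains to check \eqref{eqn:Dioph}.

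Let $J\subset J_0$, let $J_0$ be spanned by $u,v$, and put $M=\max(\|u\|,\|v\|)$. The generators of $J$ lie inside $J_0$, so $\nu(J)\ge M+T-1$. It therefore suffices to show that $|\lambda(z)|\gg e^{-2M}$.

This is clear if $\pm z\in\overline{J_0}$. Otherwise $\det(w,z)$ is a nonzero integer of constant sign for all primitive $w\in\overline{J_0}$. Let $\lambda$ run through the arc of all support functionals at points of $\overline{J_0}$. Then $\lambda(z)$ is monotone, and it does not vanish, because $\overline{J_0}$ avoids $E$. It changes by at least $2c(u)$ at $u$ and by at least $2c(v)$ at $v$. So in between $|\lambda(z)|\ge2\min(c(u),c(v))\gg e^{-2M}$.
\proofend

\begin{lemma} \label{lm:gaps}
Let $J$ be a good cone and $\nu=\nu(J)$.
\begin{enumerate}
\item[1)] If two distinct primitive vectors in $J$ have norms at most $R$, then their norms differ by at least $\frac12e^{T-2\nu}$.
\item[2)] Let a cone $A\subset J$ contain a primitive vector of norm at most $R$, and let $w=w(A)$. Every other primitive vector in $A$ has norm at least $\|w\|+\nu-1$. In particular, $\|w\|\le R$ and
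$$
\sum_{y\in A,\ y\ne w}c(y)|y|\lesssim e^{-2\nu}c(w).
$$
\item[3)] Suppose, in addition, that both parts $A_-,A_+$ into which $w$ divides $A$ contain primitive vectors of norm at most $R$. Then $y_\pm=w(A_\pm)$ are neighbors of $w$. Unless $w$ is the mediant of $J$, their norms differ by at least $\nu-1$.
\end{enumerate}
\end{lemma}

\proof
Item 1) follows from \eqref{eqn:linear} and \eqref{eqn:Dioph}.

Let the cone of $w$ be spanned by $u_-,u_+$. Any other primitive $y\in A$ is the sum of $w$ and a nonzero integer vector of $\overline J$. Hence $\|y\|\ge\lambda(y)\ge\|w\|+\nu-1$. Together with \eqref{eqn:tail}, this proves 2).

The cone of $y_\pm$ contains $A_\pm$ and lies in a child of the cone of $w$, so $w$ is one of its generators. Thus $y_\pm=u_\pm+j_\pm w$ with $j_\pm\ge1$, and
$$
y_+-y_-=(k+1)u_++(k-1)u_-,\qquad k=j_+-j_-.
$$
If $k\ne0$, this vector or its negative lies in $\overline J$. If $k=0$ and $w$ is not the mediant of $J$, the same is true, because $\pm(u_+-u_-)$ is a generator of the parent of the cone of $w$. Now \eqref{eqn:linear} gives 3).
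\proofend

\section{Coincidences of lengths} \label{sect:coinc}

A \emph{coincidence} is a pair $(v,v')$ of primitive vectors with
$$
\|v\|=\|v'\|\le R,\qquad v'\notin\Gamma v.
$$
We shall show that there are $O(R^{1+\eps})$ coincidences.

\subsection{Monotone families} \label{subsect:mono}

Call a set of pairs $(v,v')$ \emph{monotone} if $\arg v'$ is a strictly monotone function of $\arg v$ on it.

\begin{lemma} \label{lm:mono}
Apart from $O(R\log^4R)$ pairs, the coincidences split into $O(\log^4R)$ monotone families.
\end{lemma}

\proof
There are $O(T^4)$ pairs of short vectors. Consider the coincidences in $S\times S'$, where $S,S'$ is one of the $O(T^4)$ pairs of sectors. Fix support functionals $\lambda$ in $S$ and $\lambda'$ in $S'$. Each of these coincidences satisfies
$$
\lambda(v)-\lambda'(v')=O^*(e^{-2T}).
$$
By Cramer's rule, they do not span $\R^4$. So they all satisfy one relation $n(v)=n'(v')$, where $n,n'$ are linear functionals, not both zero.

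By strict convexity, a lattice line contains at most two vectors of a given norm. Hence a given vector belongs to $O(R)$ coincidences. This disposes of the cases $n=0$ and $n'=0$, and it allows us to discard a bounded number of directions of $v$ and of $v'$. The remaining pairs satisfy
$$
\frac{\|v\|}{|n(v)|}=\frac{\|v'\|}{|n'(v')|}.
$$
The norm is strictly convex on the line $n=1$. So, after the kernel of $n$ and the direction of the minimum are removed, $S$ splits into at most three cones on which the left hand side is a strictly monotone function of $\arg v$. The same holds for $S'$. This gives at most nine monotone families.
\proofend

\subsection{A pair of good cones} \label{subsect:box}

The following estimate is the main step of the proof.

\begin{lemma} \label{lm:box}
If $J,J'$ are good cones, then the number of coincidences in $J\times J'$ is
$$
O_\eps\big(R^\eps\min(\wt(J),\wt(J'))\big).
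$$
\end{lemma}

The proof occupies the rest of this subsection. By symmetry we may assume that $\nu=\nu(J)\ge\nu'=\nu(J')$, so that $J$ has the smaller weight. Put
$$
\eta=e^{-2\nu'}\le e^{-2T}.
$$
We may also assume that there are at least two coincidences in $J\times J'$.

\begin{lemma} \label{lm:graph}
There is an invertible matrix $g$ such that $v'=gv$ for all coincidences in $J\times J'$. One has $g=G/D$, where $D$ is a positive integer, $G$ is an integer matrix, and $D$ and the entries of $G$ are $O(R^2)$.
\end{lemma}

\proof
Take two coincidences $(v_1,v_1')$ and $(v_2,v_2')$. By item 1) of Lemma \ref{lm:gaps}, $v_1\ne v_2$ and $v_1'\ne v_2'$. Define $g$ by $gv_i=v_i'$, and let $D=|\det(v_1,v_2)|$.

For any coincidence $(v,v')$ in $J\times J'$, write $Dv=a_1v_1+a_2v_2$ with integers $a_i=O(R^2)$. The integer vector $z=Dv'-a_1v_1'-a_2v_2'$ has height $O(R^3)$. Applying \eqref{eqn:linear} in both cones, we get $\lambda'(z)=O^*(\eta)$ for a support functional $\lambda'$ in $J'$. By \eqref{eqn:Dioph}, $z=0$.
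\proofend

Put $\delta=|\det g|$, and consider the function
$$
f(z)=\|z\|-\|gz\|\qquad\text{on the cone}\quad I=J\cap g^{-1}J'.
$$
We call the first components of our coincidences the \emph{zeros}; the function $f$ vanishes at them. By gradients of $f$ we mean its gradients in irrational directions and their one-sided limits. Since $|\det(w',gz)|=|\det(\delta g^{-1}w',z)|$, the gradient of $f$ changes across a cone $A\subset I$ by
\begin{equation} \label{eqn:change}
2\det\big(\sigma(A)-\delta g^{-1}\sigma(gA),\ \cdot\,\big).
\end{equation}
The gradient varies by $O^*(\eta)$ on $I$, and there are two zeros. Therefore
\begin{equation} \label{eqn:fsmall}
f(z)=O^*(\eta)\qquad\text{for } z\in I,\ |z|\ll R.
\end{equation}

\begin{lemma} \label{lm:integral}
The matrix $g$ does not belong to $GL(2,\Z)$.
\end{lemma}

\proof
Suppose that it does. Let $A$ be the cone spanned by two zeros, and let $M$ be the supremum of $|f(z)|/|z|$ on $A$. The gradient of $f$ jumps by $2(c(w)-c(gw))\det(w,\cdot)$ at a primitive vector $w$. By \eqref{eqn:c},
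$$
|c(w)-c(gw)|\ll\big(e^{-2\|w\|}+e^{-2\|gw\|}\big)M|w|.
$$
Neither $A$ nor $gA$ contains a short vector, and $|w|\lesssim|gw|$. So \eqref{eqn:tail} shows that the gradient varies on $A$ by $O^*(Me^{-2T})$. As $f$ vanishes on both sides of $A$, the gradient itself is $O^*(Me^{-2T})$. Thus $M\lesssim Me^{-2T}$, that is, $M=0$.

The cone $A$ contains a pair of neighbors and their sum. The functions $t$ and $t\circ g$ agree on these three vectors, so they agree everywhere, by the first identity in \eqref{eqn:trace}. Hence $g\in\Gamma$, contrary to the definition of a coincidence.
\proofend

Order the zeros by argument, and group them into disjoint consecutive triples, leaving out at most two. The cone spanned by the outer vectors of a triple is called a \emph{block}. The blocks are disjoint and lie in $I$.

\begin{lemma} \label{lm:block}
On a block $B$, all gradients of $f$ are $O^*(c(w(B)))$.
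\end{lemma}

\proof
Let the triple be $z_1,z_2,z_3$, with $z_2=az_1+bz_3$. The numbers $a,b$ and their inverses are $O(R^2)$. Since $\|gz_i\|=\|z_i\|$, the defect in Lemma \ref{lm:Dowker} is the same for $B$ and for $gB$. For $gB$, the term of the leading vector shows that the defect is $\gtrsim c(w(gB))$. For $B$, item 2) of Lemma \ref{lm:gaps} shows that it is $\lesssim c(w(B))$. Hence $c(w(gB))\lesssim c(w(B))$.

It follows that the gradient of $f$ varies on $B$ by $O^*(c(w(B)))$. The claim follows, because $f(z_1)=f(z_3)=0$.
\proofend

Let $Y$ be the set of leading vectors of the blocks. We have to bound $|Y|$. Call a primitive vector $w\in J$ a \emph{fork} if it has descendants in $Y$ on both sides. Call it a \emph{double fork} if it has descendants on both sides that are forks.

\begin{lemma} \label{lm:forks}
The number of double forks is $O_\eps(R^\eps)$.
\end{lemma}

\proof
We first record an elementary fact. Let $p\in\Z^2$ and $\tilde p\in D^{-1}\Z^2$ be nonzero vectors of size $O^*(1)$, and let $a,\tilde a>0$. Then
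\begin{equation} \label{eqn:parallel}
ap-\tilde a\tilde p=O^*\big(\eta(a+\tilde a)\big)
\quad\Longrightarrow\quad
\tilde p=\rho\,p,\ \ \rho>0,\ \ a=\rho\,\tilde a\,(1+O^*(\eta)).
\end{equation}
Indeed, comparing sizes gives $a\lesssim\tilde a\lesssim a$. Then $\det(p,\tilde p)=O^*(\eta)$, and this element of $D^{-1}\Z$ must vanish. The rest follows. Note that $\delta g^{-1}$ is, up to sign, the adjugate of $g$, so it maps $\Z^2$ into $D^{-1}\Z^2$.

Let $w$ be a double fork. On each side of $w$ there are two descendants in $Y$ that do not form a chain. The descendants on one side that are neighbors of $w$ do form a chain. So we can choose blocks $B_-,B_+$, one on each side, whose leading vectors are descendants of $w$ but not neighbors of $w$.

Let $A$ be the smallest cone containing $B_-$ and $B_+$. It lies in $I$ and in the cone of $w$, and it contains $w$, so $w(A)=w$. Define $A_\pm$ and $y_\pm$ as in Lemma \ref{lm:gaps}, and let $y$ be the one of $y_\pm$ with the smaller norm. Since $y_\pm$ are neighbors of $w$, we have $w(B_\pm)\ne y_\pm$. Hence $\|w(B_\pm)\|\ge\|y\|+\nu-1$. By Lemma \ref{lm:block}, the gradients of $f$ at both ends of $A$ are $O^*(\eta\,c(y))$. Now \eqref{eqn:change} gives
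\begin{equation} \label{eqn:balance}
\sigma(A)-\delta g^{-1}\sigma(gA)=O^*(\eta\,c(y)).
\end{equation}

\medskip
\emph{The leading terms.} Let $w'=w(gA)$. By item 2) of Lemma \ref{lm:gaps}, equation \eqref{eqn:balance} implies
$$
c(w)\,w-c(w')\,\delta g^{-1}w'=O^*\big(\eta\,(c(w)+c(w'))\big).
$$
By \eqref{eqn:parallel}, $gw=sw'$ for some $s>0$, and $c(w)=(\delta/s)\,c(w')(1+O^*(\eta))$. Using \eqref{eqn:c}, we get
$$
\|w\|-\|w'\|=\tfrac12\log(s/\delta)+O^*(\eta).
$$
On the other hand, $\|w\|=s\|w'\|+O^*(\eta)$ by \eqref{eqn:fsmall}. Therefore
\begin{equation} \label{eqn:s}
(s-1)\|w'\|=\tfrac12\log(s/\delta)+O^*(\eta).
\end{equation}

The number $sD$ is the greatest common divisor of the entries of $Gw$. Since $w$ is primitive, it divides $\det G$, a nonzero integer of size $O(R^4)$. By the divisor bound, $s$ takes $O_\eps(R^\eps)$ values. If $s\ne1$, then $|s-1|\ge1/D$, and \eqref{eqn:s} determines $\|w'\|$ up to $O^*(\eta)$. By item 1) of Lemma \ref{lm:gaps}, applied to $J'$, each value $s\ne1$ arises from at most one double fork.

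\medskip
\emph{The next terms.} It remains to consider $s=1$. We show that in this case $w$ is the mediant of $J$ or $w'$ is the mediant of $J'$, which accounts for at most two more double forks. Suppose that neither holds.

We have $gw=w'$. By \eqref{eqn:s}, $\delta=1+O^*(\eta)$, and so $\delta=1$, because $\delta\in D^{-1}\Z$. The vector $w'$ divides $gA$ into the parts $gA_\pm$. Let $y'$ be the one of their two leading vectors with the smaller norm. By items 2) and 3) of Lemma \ref{lm:gaps}, $y'$ is a neighbor of $w'$, and
$$
\sigma(A)=c(w)\,w+c(y)\big(y+O^*(\eta)\big),\qquad
\sigma(gA)=c(w')\,w'+c(y')\big(y'+O^*(\eta)\big).
$$

The gradient of $f$ varies on $A_+$ by $O^*(c(y)+c(y'))$, and it is $O^*(c(y))$ on $B_+$. Hence
$$
\|w\|-\|w'\|=f(w)=O^*(c(y)+c(y')).
$$
Both norms are at least $\nu'$, so the derivative bound in \eqref{eqn:c} yields
$$
c(w)-c(w')=O^*\big(\eta\,(c(y)+c(y'))\big).
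$$
Thus the leading terms in \eqref{eqn:balance} cancel with enough accuracy to expose the next ones:
$$
c(y)\,y-c(y')\,g^{-1}y'=O^*\big(\eta\,(c(y)+c(y'))\big).
$$
By \eqref{eqn:parallel}, $gy$ is a positive multiple of $y'$. Since
$$
|\det(w',gy)|=|\det(w,y)|=1=|\det(w',y')|,
$$
we have $gy=y'$. So $g$ takes the basis $w,y$ of $\Z^2$ to the basis $w',y'$. This contradicts Lemma \ref{lm:integral}.
\proofend

\paragraph{Proof of Lemma \ref{lm:box}.}
Let $E$ be the set of rays of those forks that have no forks among their descendants. In a binary tree, $k$ pairwise incomparable vertices have $k-1$ distinct nearest common ancestors of pairs. In our case these ancestors are double forks. Hence $|E|=O_\eps(R^\eps)$ by Lemma \ref{lm:forks}. If there are no forks, let $E$ be a boundary ray of $J$.

Apply Lemma \ref{lm:avoid} to $J$ and $E$. A resulting cone $J_1$ contains no fork, since it would then contain a ray of $E$. So $Y\cap J_1$ is a chain, and it has $O(\wt(J_1))$ elements. Summing over $J_1$ and adding the uncovered vectors, we obtain
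$$
|Y|\ll|E|\wt(J)\log R.
$$
The number of coincidences in $J\times J'$ is at most $3|Y|+2$. As $\eps$ is arbitrary, the lemma follows.
\proofend

\subsection{Proofs of the theorems} \label{subsect:proofs}

\paragraph{Proof of Theorem \ref{thm:tori}.}
Take $R=L/2$. By Lemma \ref{lm:mono}, it suffices to bound the number of coincidences in one monotone family by $O(R^{1+\eps})$.

Use the good cones of Lemma \ref{lm:cover} for both components. A vector occurs at most once as a first component in the family, and at most once as a second component. So all but $O(R\log^3R)$ of the pairs lie in products $J\times J'$ of good cones.

List the products that meet the family in the order in which the family visits them. By monotonicity, each product on the list has a first factor or a second factor that has not appeared in that position before. Therefore the sum of $\min(\wt(J),\wt(J'))$ over the list is at most twice the total weight of the good cones, that is, $O(R\log^4R)$. Lemma \ref{lm:box} completes the proof.
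\proofend

\paragraph{Proof of Theorem \ref{thm:Markov}.}
Let $\Sigma$ be the modular torus. Two different triples with the same largest entry $m\le X$ give primitive vectors in different $\Gamma$-orbits with $t(v)=t(v')=3m$. They form a coincidence with $R=\log(3X)$. Hence there are $O((\log X)^{1+\eps})$ such triples. Combining this with \eqref{eqn:Zag} gives the number of distinct Markov numbers.
\proofend

\subsection{Remarks on the exceptional set} \label{subsect:remarks}

The flatness of the unit ball alone bounds each individual multiplicity. Three integer vectors of the same norm at most $R$ in one sector would be collinear by Cramer's rule, and this contradicts strict convexity. So every multiplicity is $O(\log^2R)$. This is a direct consequence of the picture in \cite{MR1,MR2}, and we claim no novelty for it. A bound of this kind does not show that any particular length is free of coincidences; for that we needed Lemma \ref{lm:forks}.

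The exponent $1$ in our estimates comes from long chains of the form $u+jw$, such as the Fibonacci and Pell branches of the Markov tree. We have bounded their contribution simply by their length. Along such chains the equality of lengths becomes an exponential Diophantine equation. Can one use this to replace $L^{1+\eps}$ by $L^\eps$ in Theorem \ref{thm:tori}? No argument valid for all tori can remove the exceptional set, since coincidences do occur on some of them \cite{MP}.

Finally, it is natural to ask about higher genus. Is it true on every hyperbolic surface that almost all simple closed geodesics share their length only with their images under isometries, once the surfaces with additional symmetries of the simple length function are taken into account?

\end{document}
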